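# Quasi-periodic solutions for plate and wave equations on arbitrary compact manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** *We consider the nonlinear plate equation with rotational inertia on an arbitrary compact manifold of dimension two or three, with or without boundary, and the wave equation with a nonlocal smoothing nonlinearity in any dimension. For almost every mass we construct small amplitude quasi-periodic solutions with any number of frequencies. No symmetry or integrability is assumed, and the only information used on the high eigenvalues is the Weyl law. The main step is a separation property of the singular sites: for most frequencies, the resonances in a chain must lie on straight lines through a single site.*

## 1. Introduction and results

Let $M$ be a smooth, compact, connected Riemannian manifold of dimension $D\ge2$. It may have a smooth boundary, so bounded smooth domains of $\mathbb R^D$ are included. Let $A=-\Delta+V$, with $V\ge0$ smooth and with Dirichlet boundary conditions. We look for small quasi-periodic solutions of the hinged plate equation with rotational inertia
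$$(1+\alpha A)u_{tt}+A^2u+\mu u+f(x,u)=0,\qquad u=Au=0\ \text{ on }\partial M,\tag{1.1}$$
and of the wave equation with a nonlocal smoothing nonlinearity
$$v_{tt}+Av+\mu v+\Phi f(x,\Phi v)=0,\qquad \Phi=(1+A)^{-s}.\tag{1.2}$$
Here $\alpha,\mu,s>0$, and $f(x,u)=a_3(x)u^3+\dots+a_p(x)u^p$ has smooth real coefficients.

In one space dimension, periodic and quasi-periodic solutions of Hamiltonian PDEs go back to Kuksin [22], Wayne [26] and Craig and Wayne [11]. Higher dimensional tori were first treated by Bourgain [8], [9], [10], and later by KAM methods; see [14], and [13] for the beam equation. Smoothing nonlinearities were considered by Geng and You [17] with periodic boundary conditions. Gentile and Procesi [18] constructed periodic solutions of the Schrödinger equation with such a nonlinearity on a cube with Dirichlet conditions, and removed the smoothing in [19].

As stressed in [18], all these works rest on a *separation of the resonant sites*: the Fourier modes with a small divisor must form small clusters, far from each other. This property is deduced from an explicit knowledge of the spectrum, and so the theory has advanced one geometry at a time. It now covers tori with a potential [5], flat tori [7], Lie groups and homogeneous spaces [6], spheres [20] and, for two forcing frequencies, the disk [12].

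For general geometry one has almost global existence [3], [24], and periodic solutions of the forced Kirchhoff equation [2], whose linearisation is essentially diagonal. Forced periodic solutions for strongly regularising nonlinearities are constructed in [15]. To our knowledge, no quasi-periodic solutions of a local equation have been obtained on a general three-dimensional manifold or domain.

The difficulty can be seen by counting. At energy $\Lambda$ the linearised nonlinearity shifts the frequencies by a relative amount $\Lambda^{-b}$, where $b=1+4s$ for (1.2) and $b=3$ for (1.1). There are about $\Lambda^{2D-1}$ pairs of linear frequencies at bounded distance from each other. Excluding every resonance between two of them therefore costs a measure $\Lambda^{2D-1-b}$. For the plate in dimension three this is $\Lambda^2$, so the second Melnikov conditions cannot be imposed in this way.

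We accept the resonances and control their geometry instead. The entries of a bounded matrix cannot all be as large as its norm. To exploit this, we measure the coupling between two time harmonics by a Hilbert–Schmidt norm, and we average it over the frequency vector. We find that a strongly coupled pair of sites cannot coexist with a nearby site which is at least as resonant, unless the three sites are collinear. Applied to the most resonant site of a chain, this shows that the whole chain lies on lines through that site. A second average shows that these lines are short.

The rest of the proof is a multiscale analysis in the spirit of Fröhlich and Spencer [16] and Bourgain [10], combined with a Nash–Moser scheme with cutoffs in the parameters, as in [4]. Double resonances are excluded with the operator determinant of multiparameter spectral theory [1].

Let $\lambda_j$ and $\phi_j$ be the eigenvalues and the real orthonormal eigenfunctions of $A$. We set
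$$\Omega_j^2=\frac{\lambda_j^2+\mu}{1+\alpha\lambda_j},\quad \Phi_j=(1+\alpha\lambda_j)^{-1/2}\ \text{ for (1.1)};\qquad \Omega_j^2=\lambda_j+\mu,\quad \Phi_j=(1+\lambda_j)^{-s}\ \text{ for (1.2)}.$$
Fix $\nu\ge1$ distinct indices $j_1,\dots,j_\nu$, called *tangential*. The other indices are called *normal*. We make the usual twist assumption.

**(H)** *The eigenvalues $\lambda_{j_1},\dots,\lambda_{j_\nu}$ are simple, and the matrix $T_{ik}=(2-\delta_{ik})\int_Ma_3\,\phi_{j_i}^2\phi_{j_k}^2\,dx$ is invertible.*

For $\xi\in\mathbb R_+^\nu$ define
$$\omega=\omega^0+\varepsilon\mathcal A\xi,\qquad \omega^0_i=\Omega_{j_i},\qquad \mathcal A_{ik}=\frac{3\Phi_{j_i}^2\Phi_{j_k}^2}{8\omega_i^0}\,T_{ik},\qquad \bar u(\varphi,x)=\sum_{i=1}^\nu\sqrt{\xi_i}\,\cos\varphi_i\;\phi_{j_i}(x).\tag{1.3}$$

**Theorem 1.** *Let $D=2$ or $D=3$, let $\alpha>0$, and assume (H). For almost every $\mu>0$ there are $\varepsilon_0,a,C>0$ with the following property. For each $0<\varepsilon<\varepsilon_0$ there is a set $\mathcal E\subset[1,2]^\nu$ of measure at least $1-\varepsilon^a$ such that, for $\xi\in\mathcal E$, the vector $\omega$ is rationally independent and (1.1) has a solution $u(t,x)=U(\omega t,x)$ with*
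$$U\in C^\infty(\mathbb T^\nu\times M),\qquad \sup|U-\sqrt\varepsilon\,\Phi\bar u|\le C\varepsilon .$$

**Theorem 2.** *Assume (H), and let $s>3/16$ if $D=2$, $s>15/32$ if $D=3$, and $s>(D-1)/2$ if $D\ge4$. Then the same conclusion holds for (1.2), with $v(t,x)=U(\omega t,x)$ and*
$$U\in C^\infty(\mathbb T^\nu;\operatorname{Dom}A),\qquad \sup_\varphi\|U-\sqrt\varepsilon\,\bar u\|_{\operatorname{Dom}A}\le C\varepsilon .$$

**Remarks.** (1) Assumption (H) is generic on every manifold. The spectrum is simple for generic $V$ [25]. Moreover $\det T$ is a polynomial in $a_3$. It is nonzero when $a_3$ is concentrated near a point where no $\phi_{j_i}$ vanishes, because the matrix $(2-\delta_{ik})$ is invertible. Nothing is assumed on the multiplicities or gaps of the normal eigenvalues.

(2) The method does not reach the Klein–Gordon equation ($s=0$), nor the case $\alpha=0$ in dimension three. We do not treat the Schrödinger equation or the stability of the solutions, and we do not claim that the thresholds on $s$ are optimal. For $D\ge4$ we use only the direct exclusion of resonances described above.

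## 2. Technical set-up and propositions

### 2.1. Non-resonance conditions and Lindstedt series

Let $\Omega$ and $\Phi$ be the operators with eigenvalues $\Omega_j$ and $\Phi_j$. With $u=\Phi v$ and $s=1/2$ in the case of (1.1), both equations become
$$v_{tt}+\Omega^2v+\Phi f(x,\Phi v)=0.\tag{2.1}$$
Put $\mathcal X=\operatorname{Dom}\Omega^2=\operatorname{Dom}A$. The operator $\Omega^{2s}\Phi$ is bounded, and $\Phi\mathcal X\subset L^\infty(M)$ by the Sobolev embedding.

The Weyl law with sharp remainder [21], [23] states that the number of Dirichlet eigenvalues of $-\Delta$ below $E^2$ is $c_ME^D+O(E^{D-1})$. Since $V$ is bounded and $\Omega_j=\mathrm{const}\sqrt{\lambda_j}+O(1)$, it gives
$$\#\{j:|\Omega_j-E|\le1\}\le C(1+E)^{D-1},\qquad E\ge0.\tag{2.2}$$
Also $\Omega_j\ge C^{-1}$. The next lemma is proved in Appendix A1.

**Lemma 2.1.** *For almost every $\mu>0$ there are $\gamma_*,\tau_0>0$ such that*
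$$|\omega^0\cdot k+\sigma\Omega_j+\sigma'\Omega_{j'}|\ge\gamma_*(|k|+\Omega_j+\Omega_{j'})^{-\tau_0}\tag{2.3}$$
*for all $k\in\mathbb Z^\nu\setminus\{0\}$, all normal $j,j'$ and all $\sigma,\sigma'\in\{0,\pm1\}$.*

We fix such a $\mu$ and set $v=\sqrt\varepsilon\sum_{n\in\mathbb Z^\nu}u_ne^{in\cdot\omega t}$, with real coefficients $u_n=u_{-n}\in\mathcal X$. Sequences with this symmetry are called *even*, and the points $n$ are called *sites*. With $f_\varepsilon(x,u)=\varepsilon^{-3/2}f(x,\sqrt\varepsilon u)$, equation (2.1) reads
$$F(u)_n:=\big(\Omega^2-(\omega\cdot n)^2\big)u_n+\varepsilon\Phi\,[f_\varepsilon(x,\Phi u)]_n=0.\tag{2.4}$$
The parameter $\xi$ varies in $\Xi'=[1/2,3]^\nu\supset\Xi=[1,2]^\nu$.

**Lemma 2.2.** *For every $K$ there is an even, finitely supported $u=\bar u+O(\sqrt\varepsilon)$, polynomial in $\sqrt\varepsilon$ and smooth in $\xi\in\Xi'$, such that $F(u)$ and each of its $\xi$-derivatives are $O(\varepsilon^K)$.*

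**Proof.** By (2.3), the kernel of $\Omega^2-(\omega^0\cdot n)^2$ is spanned by the modes $(n,j)=(\pm e_i,j_i)$. Insert $u=\bar u+\sum_{k\ge1}\varepsilon^{k/2}u^{(k)}$ in (2.4). The kernel equation at order $\varepsilon$ holds by the choice of $\mathcal A$.

The component of $u^{(k)}$ orthogonal to the kernel is determined at order $\varepsilon^{k/2}$. Its kernel component is then determined at order $\varepsilon^{k/2+1}$, by a linear system with matrix $\frac32\sqrt{\xi_i\xi_l}\,\Phi_{j_i}^2\Phi_{j_l}^2T_{il}$. This matrix is invertible by (H). ∎

### 2.2. The linearised operator

For $D\le3$ we fix $b$ with
$$\frac{9D-4}{8}<b\le\min\{D,1+4s\},\tag{2.5}$$
which is possible under the hypotheses of both theorems. For $D\ge4$ we set $b=1+4s>2D-1$. Let $J=\Omega^{-(b-1)/2}$, so that $J^{-1}\Phi$ is bounded.

Given $u$ and $\theta\in\mathbb R$, define on $\ell^2(\mathbb Z^\nu;L^2(M))$ the symmetric operator
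$$(L(\theta)v)_n=(\Omega^2-E_n^2)v_n+\varepsilon\sum_kJW_kJv_{n-k},\qquad E_n=\theta+\omega\cdot n,\tag{2.6}$$
where $W_k=W_{-k}=J^{-1}\Phi[\partial_uf_\varepsilon(x,\Phi u)]_k\Phi J^{-1}$. Then $L(0)$ is the differential of $F$. A translation of the sites amounts to a shift of $\theta$.

We write $L^{[\beta]}$ for the operator obtained by keeping only the terms with $|k|\le\beta$. We denote by $B(n,r)$ the Euclidean ball in $\mathbb Z^\nu$, and by $\|v\|_B$ the norm of the restriction of $v$ to $B$. Test vectors $v$ are always finitely supported, with values in $\mathcal X$. An *$r$-chain* is a sequence of sites whose consecutive distances are at most $r$.

**Definition 2.3.** *Given $\tau$, we say that $L(0)$ is solvable at scale $R$ if there is a linear map $G$, from even vectors supported in $B(0,pR)$ to even vectors supported in $B(0,2pR)$, such that*
$$\|G\psi\|_{\ell^2(\mathcal X)}\le R^{3\tau}\|\psi\|,\qquad\|L(0)G\psi-\psi\|\le R^{-3}\|\psi\|.$$

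### 2.3. Main propositions

Let $N_0$ be the smallest power of $2$ above $\varepsilon^{-\delta_0}$. The constants are chosen in this order: $c$ and $\eta$ (Proposition 2), then $\delta_0$ small, $\tau$ large, $S$ large, and finally $\varepsilon$ small. The letter $C$ denotes constants independent of $\varepsilon$ and of the scales.

**Proposition 1.** *Given $\delta_0,\tau,S$, for small $\varepsilon$ there is a family of even sequences $u(\xi)$, $\xi\in\Xi'$, such that*
$$\sum_n(1+|n|)^S\|\partial_\xi^{\mathbf a}(u-\bar u)_n\|_{\mathcal X}\le C\sqrt\varepsilon,\qquad|\mathbf a|\le\nu+2,\tag{2.7}$$
*and the following holds for $\xi\in\Xi$, with $L$ computed at $u(\xi)$.*

*(i) If $R\ge N_0$ and $L(0)$ is solvable at all scales in $[N_0,R)$, then $\|\partial_\xi^{\mathbf a}[F(u(\xi))]\|\le R^{-S}$ for $|\mathbf a|\le1$.*

*(ii) If $L(0)$ is solvable at all scales $R\ge N_0$, then $F(u)=0$ and $\|u_n\|_{\mathcal X}$ decays faster than any power of $|n|$.*

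From now on $L$ refers to this family. In particular $\|\partial_\xi^{\mathbf a}W_k\|\le C(1+|k|)^{-S}$. The core of the paper is the next statement.

**Proposition 2.** *There are $c,\eta>0$, depending only on $D,\nu,b$, and $C_*$, independent of $\tau$ and $S$, with the following property. Fix an integer $q$ and let $\varepsilon$ be small. For each dyadic $\Lambda\ge N_0/8$, all $\xi\in\Xi$ outside a set of measure $\Lambda^{-\eta}$, and every $\theta$, there is a set $\mathcal S$ of sites, called singular, such that:*

*(i) every $\Lambda^\eta$-chain in $\mathcal S$ has diameter at most $\Lambda^{1-4c}$;*

*(ii) if $\Lambda/2\le|E_n|\le2\Lambda$, $\operatorname{dist}(n,\mathcal S)>\Lambda^\eta/3$ and $\beta\le\Lambda^{\eta/(4\nu)}$, then for all $v$*
$$\|v_n\|\le\Lambda^{C_*}\|L^{[\beta]}v\|_B+\Lambda^{C_*-q\eta/5}\|v\|_B,\qquad B=B(n,\Lambda^\eta).$$

**Proposition 3.** *For suitable $\delta_0,\tau,S$ and small $\varepsilon$, there is a set $\mathcal E\subset\Xi$, with complement of measure at most $CN_0^{-\eta}$, on which $\omega$ is rationally independent and $L(0)$ is solvable at all scales $R\ge N_0$.*

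**Proof of Theorems 1 and 2.** By Propositions 1 and 3, for $\xi\in\mathcal E$ the function $\sqrt\varepsilon\sum u_ne^{in\cdot\varphi}$ belongs to $C^\infty(\mathbb T^\nu;\mathcal X)$ and gives a solution of (2.1). Its distance from $\sqrt\varepsilon\,\bar u$ is $O(\varepsilon)$ by (2.7). This proves Theorem 2.

For (1.1) we apply $\Phi$ and set $z=Au$. We get the Dirichlet system $Au=z$, $Az=-u_{tt}-\alpha z_{tt}-\mu u-f(x,u)$. Smoothness in $x$ follows by repeated use of elliptic regularity. ∎

## 3. Separation of the singular sites: proof of Proposition 2

We take $\omega$ as the parameter. It varies in a parallelepiped of size $\varepsilon$, and $\partial_\omega(\varepsilon W_k)$ is bounded. We denote by $\langle\cdot\rangle$ the mean over the frequencies corresponding to $\xi\in[3/4,5/2]^\nu$. Set
$$g=\Lambda^\eta,\qquad m=\Lambda^{D-1},\qquad w=\Lambda^{-b},\qquad h=\Lambda mw^2,\qquad\gamma_0=\frac{\varepsilon w}{\sqrt m}.$$
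We write $X\lesssim Y$ for $X\le C\Lambda^{C'\eta}Y$, where $C'$ depends only on $D,\nu,b$. Since $\log(1/\varepsilon)\le C\log\Lambda$, this absorbs all logarithms. Once $c$ is fixed, we take $\eta<c$ so small that each of the finitely many losses $\Lambda^{C'\eta}$ below is at most $\Lambda^c$.

All energies $E$ in this section lie in $[\Lambda/8,8\Lambda]$. Negative energies are reduced to positive ones by $(\theta,n)\mapsto(-\theta,-n)$.

### 3.1. Weights

Let $H=\Omega^2+\varepsilon JW_0J$, and let $\varpi_j^2$ be its ordered eigenvalues. Define
$$\Gamma_\gamma(E)=J\big(|H-E^2|+\Lambda\gamma\big)^{-1}J.$$
Let $\Gamma^0_\gamma(E)$ be the same expression with $\Omega^2$ in place of $H$. It does not depend on $\omega$.

**Lemma 3.1.** *(i) $\|\Gamma_\gamma(E)\|\le C(w/\gamma+\Lambda^{-2})$.*

*(ii) A unit interval of energies contains at most $Cm$ of the $\varpi_j$. They are Lipschitz in $\omega$ with constant $Cw$.*

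*(iii) Let $\gamma_0\le\gamma\le1$ and $H'=H+JW'J$, with $\|W'\|\le C\varepsilon$ and $\|W'\|\,\|\Gamma_\gamma(E)\|\le1/4$. Then the weight built from $H'$ satisfies $\Gamma'_\gamma(E)\lesssim\Gamma_\gamma(E)$.*

*The same statements hold with $\Omega^2$ in the role of $H$.*

**Proof.** Let $P=\mathbf 1(H\ge\Lambda^2/256)$ and $\Pi=\mathbf 1(\Omega^2\le\Lambda^2/512)$. We have $\Pi PH-\Omega^2\Pi P=\varepsilon\Pi JW_0JP$. The two spectra involved are separated by a gap of order $\Lambda^2$, so $\|\Pi P\|\le C\Lambda^{-2}\|JP\|$. Hence
$$\|JP\|\le C\Lambda^{-(b-1)/2}+C\Lambda^{-2}\|JP\|,$$
which gives $\|JP\|^2\le C\Lambda w$. This proves (i) and, by first order perturbation theory, the Lipschitz bound in (ii). The counting bound follows from (2.2) and the min-max principle.

For (iii), a Neumann series gives, for $t\ge\Lambda\gamma$,
$$\operatorname{Im}(H'-E^2-it)^{-1}\le2|H-E^2-it|^{-1}\le4(|H-E^2|+\Lambda\gamma)^{-1}.$$
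For $x\ge-E^2$ we have
$$(|x|+\Lambda\gamma)^{-1}\le C\sum_t\operatorname{Im}(x-it)^{-1}+C(x+2E^2)^{-1},$$
where $t$ runs over the dyadic numbers in $[\Lambda\gamma,\Lambda^2]$. Apply this to $x=H'-E^2$, and use $(H'+E^2)^{-1}\le2(H+E^2)^{-1}$. ∎

In Sections 3.1–3.3 we now assume $D\le3$. Then $b+1>D$, so the weights are trace class. For positive trace class operators $Y,Y'$ put
$$\mathcal B(Y,Y')=\varepsilon^2\sum_k\sum_{|\mathbf a|\le\nu}\int_{\Xi'}\operatorname{tr}\big(Y\,\partial^{\mathbf a}_\xi W_k\,Y'\,\partial^{\mathbf a}_\xi W_k\big)\,d\xi+\frac{\varepsilon^2}{m}\operatorname{tr}Y\operatorname{tr}Y'.$$
This form is bilinear, symmetric, monotone and independent of $\omega$. By the Sobolev embedding in $\xi$,
$$\varepsilon^2\operatorname{tr}\big(YW_k(\xi)Y'W_k(\xi)\big)\le C\mathcal B(Y,Y')\qquad\text{for all }k,\xi.\tag{3.1}$$

**Definition 3.2.** *Set $\Psi(E,E')=\mathcal B(\Gamma_{\gamma_0}(E),\Gamma_{\gamma_0}(E'))$ and*
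$$d(E)=\min\big\{1,\max\{\gamma_0,\min_j|\varpi_j-E|\}\big\}.$$
*Consider only sites with $\Lambda/4\le E_n\le4\Lambda$. A site is thin if $d(E_n)=\gamma_0$. A pair $(n,n+k)$ with $0<|k|\le g$ is a bad bond if $\Psi(E_n,E_{n+k})\ge\Lambda^{-\eta}$. The set $\mathcal S$ consists of the thin sites and of the endpoints of the bad bonds.*

Two thin sites at distance at most $g$ form a bad bond. Indeed, a normalised eigenvector $\psi$ of $H$ with eigenvalue of order $\Lambda^2$ satisfies $\|\Omega\psi\|\le C\Lambda$, hence $\|J\psi\|^2\ge C^{-1}\Lambda w$ by Jensen's inequality. So at a thin site $\operatorname{tr}\Gamma_{\gamma_0}\ge C^{-1}w/\gamma_0=C^{-1}\sqrt m/\varepsilon$.

Let $K=\varepsilon h/\gamma_0$. Then $K^2=\Lambda^{3D-1-2b}$ and $hm=\Lambda^{2D-1-2b}$. The lower bound in (2.5) is exactly the inequality $(3D-1-2b)/3<2b+1-2D$. We can therefore choose a power $\ell$ of $\Lambda$, and $0<c\le1/40$, such that
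$$hm\ell\le\Lambda^{-4c},\qquad K^2\ell^{-3}\le\Lambda^{-12c}.\tag{3.2}$$
By (2.5) we also have
$$\ell\le\Lambda^{1-4c},\qquad\ell w\sqrt m\le\Lambda^{-1/4}.\tag{3.3}$$

### 3.2. Averages over the frequency

**Lemma 3.3.** *Let $0<|k|\le g$, and let the integrals run over $\Lambda/5\le E\le5\Lambda$. Then*
$$\Big\langle\int\Psi(E,E+\omega\cdot k)\,dE\Big\rangle\lesssim\varepsilon h.\tag{3.4}$$
*If $y\in\mathbb Z^\nu\setminus\mathbb Rk$, $|y|\le10\ell g$ and $\gamma_0\le\gamma\le1$, then*
$$\Big\langle\int\Psi(E,E+\omega\cdot k)\,\mathbf 1\big(d(E+\omega\cdot y)\le3\gamma\big)\,dE\Big\rangle\lesssim hm\gamma.\tag{3.5}$$

**Proof.** *Step 1: removing the dependence of the weights on $\omega$.* Let $k^*,y^*$ be the basis dual to $k,y$ in their span. Since $|k\wedge y|\ge1$, we have $|k^*|\le|y|$ and $|y^*|\le g$. Consider the translation
$$(E,\omega)\mapsto\big(E+t,\ \omega-t(k^*+y^*)+t'k^*\big),\qquad0\le t,t'\le\rho:=C\varepsilon w.$$
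It adds $t$ to $E$, adds $t'$ to $E'=E+\omega\cdot k$, and leaves $E+\omega\cdot y$ fixed. For (3.4) we take instead $k^*=k/|k|^2$ and $y^*=0$.

By (3.3), the translation moves $\omega$ by $o(\varepsilon/\sqrt m)=o(\gamma_0/w)$. By Lemma 3.1 we may thus evaluate $H$ at the unshifted frequency. This costs a logarithm in each weight, and changes $3\gamma$ into $4\gamma$.

Make this change of variables, enlarge the domain of integration slightly, and average over $t,t'$. By the functional calculus, and by Lemma 3.1 (iii) with $W'=\varepsilon W_0$,
$$\frac1\rho\int_0^\rho\Gamma_{\gamma_0}(E+t)\,dt\lesssim\Gamma_\rho(E)\lesssim\Gamma^0_\rho(E),$$
provided the constant in $\rho$ is large. It is therefore enough to prove both bounds with $\Psi$ replaced by $\Psi^0(E,E')=\mathcal B(\Gamma^0_\rho(E),\Gamma^0_\rho(E'))$.

*Step 2: the integral of $\Psi^0$.* Let $Y$ be the integral of $\Gamma_\rho^0$ over a unit interval. Write $Y=Y_-+Y_+$, where $Y_-$ is the restriction to $\Omega\le\Lambda/16$. Using (2.2) and $D-1<b\le D\le3$, we find
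$$\operatorname{tr}Y\lesssim mw,\qquad\|Y_+\|\lesssim w,\qquad\operatorname{tr}Y_-^2\lesssim\Lambda^{-4}(1+\Lambda^{D+2-2b})\lesssim mw^2.$$
For two such operators and any bounded symmetric $W$,
$$\operatorname{tr}(YWY'W)\le\|W\|^2\Big(\|Y_+\|\operatorname{tr}Y'+\|Y'_+\|\operatorname{tr}Y+(\operatorname{tr}Y_-^2\operatorname{tr}Y_-'^2)^{1/2}\Big).$$
Hence $\mathcal B(Y,Y')\lesssim\varepsilon^2mw^2$. Summing over pairs of unit intervals gives
$$\iint_{|E-E'|\le Cg}\Psi^0\,dE\,dE'\lesssim\varepsilon^2h.$$
The variable $\omega\cdot k$ has density at most $C/\varepsilon$, so (3.4) follows.

*Step 3: the third site.* Along a line $\omega+ty^*$, the factor $\Psi^0$ is constant. The energy $E+\omega\cdot y$ moves with unit speed through an interval of length at most $C\varepsilon/|y^*|$, while each $\varpi_j$ moves with speed at most $Cwg\le1/2$. So the part of the line where $d\le4\gamma$ has length at most
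$$Cm\gamma\,(1+\varepsilon/|y^*|)\,|y^*|\lesssim m\gamma.$$
If $4\gamma\ge1$ this bound is trivial. Compared with (3.4), a length of order $\varepsilon$ is replaced by $m\gamma$, which gives (3.5). ∎

### 3.3. Stars and ladders

Let $\mathcal Y=\{ik'+k'':i\in\mathbb Z,\ |i|\le3\ell,\ |k'|\le g,\ |k''|\le7g\}$. It has $\lesssim\ell$ elements.

**Lemma 3.4.** *Outside a set of frequencies of relative measure $\lesssim\Lambda^{-4c}$, the following holds for all $\theta$. If $(n,n+k)$ is a bad bond, $n_*-n\in\mathcal Y$, and*
$$d(E_{n_*})\le\min\{d(E_n),d(E_{n+k})\},$$
*then $n_*$ lies on the line $n+\mathbb Rk$.*

**Proof.** Suppose not. Put $y=n_*-n$, and choose $\gamma\in2^{\mathbb N}\gamma_0$, with $0\in\mathbb N$, such that $\gamma\le d(E_{n_*})<2\gamma$. Shift $\theta$ by any $|t|\le\gamma/2$. Since $d\ge\gamma$ at both endpoints, their weights decrease at most by a constant factor. Moreover $d(E_{n_*}+t)\le3\gamma$.

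The integral in (3.5) is therefore at least $C^{-1}\Lambda^{-\eta}\gamma$. By Markov's inequality, this happens on a set of relative measure $\lesssim hm$. Sum over $\gamma$, $k$ and $y\in\mathcal Y$, and use (3.2). ∎

**Lemma 3.5.** *Fix $C'$, depending only on $\nu$, and let $\ell'=\ell\Lambda^{-C'\eta}$. Outside a set of frequencies of relative measure $\lesssim\Lambda^{-4c}$, there is no $\theta$ for which $\ell'$ bad bonds $(n,n+k)$ with the same $k$ lie on one segment of length $3\ell$.*

**Proof.** Fix $k$, and let $k_0$ be a primitive vector parallel to it. Partition the frequencies into cubes of side $\gamma_0/g$, and the energies into intervals $I_a=[a\gamma_0,(a+1)\gamma_0)$. For a given cube, let $\mathcal K$ be the set of indices $a$ such that $\Psi(E,E+\omega\cdot k)\ge\Lambda^{-\eta}$ for some $E\in I_a\cap[\Lambda/4,4\Lambda]$ and some $\omega$ in the cube.

By Lemma 3.1 (iii), for $a\in\mathcal K$ we have $\Psi\gtrsim1$ for all $E\in I_a$ and all $\omega$ in the cube. So (3.4) shows that the mean of $\#\mathcal K$ is $\lesssim K$. We discard the cubes with $\#\mathcal K>K\Lambda^{4c}$, and those on which $|\omega\cdot k_0|\le\varepsilon\Lambda^{-4c}$ somewhere. They have relative measure $\lesssim\Lambda^{-4c}$.

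In a remaining cube, let $Z(\omega)$ be the number of triples $(a,a',i)$ with $a,a'\in\mathcal K$, $\ell'/3\le i\le3\ell$ and
$$|(a'-a)\gamma_0-i\,\omega\cdot k_0|\le\gamma_0.$$
We have $|\omega\cdot k_0|\gg\ell\gamma_0$. Hence, for given $a,a'$, at most one value of $i$ can occur in the cube. It occurs on a fraction $\lesssim1/\ell$ of the cube. The mean of $Z$ over the cube is thus $\lesssim K^2\Lambda^{8c}/\ell$.

If there are $\ell'$ bonds as in the statement, their initial sites have energies in distinct intervals $I_a$, and so $Z\gtrsim\ell^2$. By (3.2) this happens on a fraction $\lesssim\Lambda^{-4c}$ of the cube. Finally sum over $k$. ∎

### 3.4. Conclusion

*Proof of (i) for $D\le3$.* Remove the exceptional sets of Lemmas 3.4 and 3.5. Suppose that a $g$-chain in $\mathcal S$ has diameter larger than $\ell$. We may assume that its points are distinct and its diameter is at most $\ell+g$.

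Each of its sites is within $g$ of an endpoint of a bad bond, because two neighbouring thin sites form such a bond. We obtain a family of at least $\ell/(Cg)$ bad bonds, of diameter at most $2\ell$, which is connected by steps of length at most $3g$.

Let $n_*$ be an endpoint at which $d(E_n)$ is minimal in this family. Suppose that a bond of the family lies on a line through $n_*$. Then every neighbouring bond $(n,n+k)$ satisfies $n_*-n\in\mathcal Y$. By Lemma 3.4 it also lies on a line through $n_*$. By connectedness this holds for all the bonds of the family.

There are at most $Cg^\nu$ vectors $k$. So one line carries at least $\ell/(Cg^{\nu+1})$ bonds with the same $k$, contrary to Lemma 3.5. Since $\ell\le\Lambda^{1-4c}$, part (i) follows.

*Proof of (i) for $D\ge4$.* Here we call a site singular if $\Lambda/4\le E_n\le4\Lambda$ and $\min_j|\varpi_j-E_n|\le\gamma_1:=\varepsilon w\Lambda^\eta$. Two singular sites at distance at most $g$ give $|\omega\cdot k+\varpi_j-\varpi_{j'}|\le2\gamma_1$, with $0<|k|\le g$. By Lemma 3.1 (ii), all these events together have relative measure $\lesssim\Lambda m^2w=\Lambda^{2D-1-b}$. This is at most $\Lambda^{-4c}$ for small $c$. Off this set, every $g$-chain in $\mathcal S$ is a single point.

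*Proof of (ii).* If $n$ and $n-k$ are not singular and $0<|k|\le g$, then
$$\varepsilon\big\|\,|H-E_n^2|^{-1/2}JW_kJ\,|H-E_{n-k}^2|^{-1/2}\big\|\le C\Lambda^{-\eta/2}.$$
This follows from (3.1) if $D\le3$, and from Lemma 3.1 (i) if $D\ge4$.

Put $z_n=|H-E_n^2|^{1/2}v_n$, and use the identity
$$(H-E_n^2)v_n=(L^{[\beta]}v)_n-\varepsilon\sum_{0<|k|\le\beta}JW_kJv_{n-k}.$$
The sum has at most $C\Lambda^{\eta/4}$ terms. Therefore, if $B(n,\beta)$ contains no singular site,
$$\|z_n\|\le C(\Lambda\gamma_0)^{-1/2}\|(L^{[\beta]}v)_n\|+\Lambda^{-\eta/5}\max_{|k|\le\beta}\|z_{n-k}\|.$$
Iterate this $q$ times. At the last step use
$$\|z_n\|^2\le\|(H-E_n^2)v_n\|\,\|v_n\|,\qquad\text{hence}\qquad\|z_n\|\le\|(L^{[\beta]}v)_n\|+C\max_{|k|\le\beta}\|v_{n-k}\|.$$
Since $\|v_n\|\le C(\Lambda\gamma_0)^{-1/2}\|z_n\|$ and $\varepsilon^{-1}\le(8\Lambda)^{1/\delta_0}$, part (ii) follows. ∎

## 4. Multiscale analysis: proof of Proposition 3

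Set $\kappa=c/10$, $\chi=100/c$ and $\delta=\eta/(8\nu\chi)$. Choose $\delta_0$ so small that $N_0^{4\chi(\tau_0+1)}\le\varepsilon^{-1/4}$. In this section the scales $N\ge N_0$ are dyadic, and we write $L=L(\theta)$ and $L_N=L^{[N^\delta]}$. We take $S\ge4\tau$ so large that $\|L-L_N\|\le N^{-8\tau}$. The symbol $E$ denotes multiplication by $E_n$.

### 4.1. Modes and measure estimates

**Definition 4.1.** *An $N$-mode at $n$ is a unit vector $v$ supported in $B(n,N^{1-c})$ with $\|Lv\|\le N^{-\tau}$, where $|E_n|\le N$. It is definite if $|\langle v,Ev\rangle|\ge\frac14\|Ev\|$. There is a simple resonance at $n$, on scale $N$, if there is a definite $N$-mode at $n$ or if $|E_n|\le N^{-\tau/4}$.*

Every mode satisfies $\|Ev\|^2=\langle v,\Omega^2v\rangle+o(1)\ge C^{-1}$.

**Lemma 4.2.** *If $\tau$ is large, the following hold for all $\xi\in\Xi$ outside a set of measure $N^{-1}$.*

*(i) $|\omega\cdot y|>N^{-\tau/4}$ for $0<|y|\le N^2$.*

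*(ii) For no $\theta$ are there simple resonances on scale $N$ at two sites $n^1,n^2$ with $20N^{1-c}\le|n^1-n^2|\le2N^2$.*

**Proof.** Part (i) is immediate, because $\varepsilon^{-1}\le N^{1/\delta_0}$. For (ii), translate so that $n^1=0$. Fix $n^2$ and the types of the two resonances. The set of bad frequencies is closed. We estimate it on each line $\omega+te$, where $e=n^2/|n^2|$.

For $a=1,2$, let $L^a(\theta,t)$ be the compression of $L$ to $B(n^a,N^{1-c})$ if the resonance at $n^a$ is a definite mode. Otherwise let it be the scalar $E_{n^a}$. At a bad point $(\theta,t)$ there are unit vectors $v^a$ with $\|L^av^a\|\le N^{-\tau/4}$.

The first and second derivatives of $L^a$ are bounded by $N^{C_1}$, with $C_1$ independent of $\tau$. The rank of its spectral projection on $[-1,1]$ has the same bound. Moreover $\partial_\theta L=-2E$, and $\partial_tL=-2E\,(e\cdot n)+O(1)$. By definiteness,
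$$|\langle v^a,\partial_\theta L^av^a\rangle|\ge C^{-1},\qquad\left|\frac{\langle v^a,\partial_tL^av^a\rangle}{\langle v^a,\partial_\theta L^av^a\rangle}-e\cdot n^a\right|\le5N^{1-c}.\tag{4.1}$$

Cover the relevant region of the $(\theta,t)$-plane by squares of side $\rho=N^{-6C_1-1}$. In one square, fix a bad point and form there the operator
$$\Delta=\partial_\theta L^1\otimes\partial_tL^2-\partial_tL^1\otimes\partial_\theta L^2.$$
Suppose that the square contains $\lfloor N^{2C_1}\rfloor+1$ bad points $(\theta_i,t_i)$, at mutual distances at least $N^{-\tau/4}/\rho$. Put $\Delta_{ij}=\langle v_i^1\otimes v_i^2,\Delta\,v_j^1\otimes v_j^2\rangle$. By (4.1), $|\Delta_{ii}|\ge C^{-1}$.

For $i\ne j$, the symmetry of $L^a$ gives $\langle v_i^a,(L^a(\theta_i,t_i)-L^a(\theta_j,t_j))v_j^a\rangle=O(N^{-\tau/4})$. Expand the difference to first order. This shows that the $2\times2$ matrix with rows $(\langle v_i^a,\partial_\theta L^av_j^a\rangle,\langle v_i^a,\partial_tL^av_j^a\rangle)$ maps a unit vector to a vector of size $O(N^{C_1}\rho)$. Its determinant is $\Delta_{ij}$, so $\Delta_{ij}=O(N^{2C_1}\rho)$.

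Now replace each $v_i^a$ by its spectral projection on $[-1,1]$ for $L^a$ at the fixed point. This changes the entries by $O(N^{3C_1}\rho)$. The new matrix is strictly diagonally dominant, but its rank is at most $N^{2C_1}$, which is less than its size. This is a contradiction.

Hence the bad values of $t$ have measure at most $N^{C_2-\tau/4}$, with $C_2$ independent of $\tau$. Integrate over the lines, divide by the volume of the frequency domain, and sum over $n^2$ and the types. ∎

We define $\mathcal E$ by removing from $\Xi$ the exceptional sets of Lemma 4.2 for all $N\ge N_0$, and those of Proposition 2 for all $\Lambda\ge N_0/8$. The removed set has measure at most $CN_0^{-\eta}$, and $\omega$ is rationally independent on $\mathcal E$. From now on $\xi\in\mathcal E$.

### 4.2. The inductive statements

Let $Z_y$ be the span of the $2\nu$ vectors $\phi_{j_i}$ placed at the sites $y\pm e_i$. We prove the following statements by induction on $N$. The first three are understood for all $\theta$.

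**(A$_N$)** *There is a partition of $\mathbb Z^\nu$ into clusters, symmetric under $n\mapsto-n$ if $\theta=0$, with the following property. Each cluster $\mathcal C$ containing a site with $|E_n|\le2N$ has diameter at most $N^{1-2c}$, and for all $v$*
$$\|L_N\mathbf 1_{\mathcal C}v\|\le N^{\kappa\tau}\|L_Nv\|_{\mathcal C^+}+N^{-4\tau}\|v\|_{\mathcal C^+},\tag{4.2}$$
*where $\mathcal C^+$ is the $N^{1-2c}$-neighbourhood of $\mathcal C$.*

**(B$_N$)** *For each $N$-mode $v$ there is $v^*$ with $\|(1+|E|)(v-v^*)\|\le2N_0^{-1}-N^{-1}$, such that either*

*(a) on the support of $v^*$, $E_n$ has constant sign and varies by at most a factor $2$; or*

*(b) $v^*\in Z_y$ for some $y$ with $|E_y|\le2\sqrt\varepsilon$.*

**(C$_N$)** *If there is an $N$-mode at $n$, there is a simple resonance on scale $N$ within distance $2N^{1-c}$ of $n$. For $\theta=0$ there is no even $N$-mode at $0$.*

**(D$_N$)** *$L(0)$ is solvable at all scales $R$ with $N_0\le R\le\sqrt N$.*

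Proposition 3 follows from (D$_N$). Note that (C$_N$) and Lemma 4.2 (ii) imply:
$$\text{there are no }N\text{-modes at two sites with }30N^{1-c}\le|n-n'|\le N^2.\tag{4.3}$$

The scales $N\le N_0^{2\chi}$ are called *initial*. On them we use the following observation. Call $(n,j)$ *resonant* if $|E_n|\le4N$ and $|\Omega_j-|E_n||\le\sqrt\varepsilon$. Two resonant pairs with $|n-n'|\le4N$ give
$$|\omega^0\cdot(n-n')-\sigma\Omega_j+\sigma'\Omega_{j'}|\le3\sqrt\varepsilon,$$
where $\sigma,\sigma'$ are the signs of $E_n,E_{n'}$. If $j=j_i$ is tangential, set $y=n-\sigma e_i$, so that $|E_y|\le2\sqrt\varepsilon$, and define $y'$ in the same way. By (2.3) and the choice of $\delta_0$, only two cases are possible:
$$j,j'\text{ are normal and }n=n',\qquad\text{or}\qquad j,j'\text{ are tangential and }y=y'.\tag{4.4}$$

### 4.3. Proof of (A$_N$)

Put $\beta=N^\delta$. Call a site $n$ *safe* if, for all $v$,
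$$\|v_n\|\le N^{\kappa\tau/2}\|L_Nv\|_B+N^{-5\tau}\|v\|_B,\qquad B=B(n,N^{1-3c}).$$
We claim that *a $2\beta$-chain of unsafe sites which starts at a site with $|E_n|\le3N$ has diameter at most $N^{1-3c}$.*

Assume the claim. Join two sites if their distance is at most $\beta$ and at least one of them is unsafe. Let the clusters be the connected components. They have the required diameter and symmetry. The commutator $[L_N,\mathbf 1_{\mathcal C}]$ involves only pairs of sites within distance $\beta$, one in $\mathcal C$ and the other outside. Both sites of such a pair are safe. Summing the safety estimates over them gives (4.2), for $\tau$ large.

*The claim on an initial scale.* If $|E_n|\le4N$ and $n$ carries no resonant pair, then
$$\|v_n\|\le C\varepsilon^{-1/2}\|(L_Nv)_n\|+C\sqrt\varepsilon\max_{n'\in B(n,\beta)}\|v_{n'}\|.$$
By a bounded number of iterations, every unsafe site is within $C\beta$ of a site carrying a resonant pair. By (4.4), the chain has diameter at most $C\beta$.

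*The claim on the other scales.* Let $N_1\ge N_0$ be the largest dyadic number not exceeding $N^{1/\chi}$.

Suppose first that the chain contains a site with $N_1/3\le|E_n|\le4N$. Choose a dyadic $\Lambda$ with $0.7\Lambda\le|E_n|\le1.4\Lambda$. Apply Proposition 2 (ii), with $q$ large in terms of $\tau$. As long as the energies stay in $[\Lambda/2,2\Lambda]$, every site of the chain is within $\Lambda^\eta/3$ of $\mathcal S$. By Proposition 2 (i), the chain stays within $\Lambda^{1-4c}+\Lambda^\eta$ of $n$. In particular it never leaves that range of energies, and the claim holds.

Otherwise $|E_n|<N_1/3$ along the whole chain. Let $n$ be a site with $|E_n|\le N_1$ at which there is no $N_1$-mode, and let $\mathcal C$ be its cluster on scale $N_1$. Then $\|v_n\|\le\|\mathbf 1_{\mathcal C}v\|\le N_1^\tau\|L\mathbf 1_{\mathcal C}v\|$. We use (A$_{N_1}$), together with the fact that $L_N-L_{N_1}$ has norm at most $2N_1^{-8\tau}$ and range at most $\beta$. This gives
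$$\|v_n\|\le N_1^{2\tau}\|L_Nv\|_{B'}+N_1^{-\tau}\max_{n'\in B'}\|v_{n'}\|,\qquad B'=B(n,N_1^{1-c}).$$
Iterate this $\lceil6\chi\rceil$ times. We find that every site of the chain is within $CN_1^{1-c}$ of a site at which there is an $N_1$-mode. By (4.3) on scale $N_1$, the chain has diameter at most $CN_1^{1-c}$. ∎

### 4.4. Proof of (B$_N$)

On an initial scale, an $N$-mode satisfies $\|(\Omega^2-E^2)v\|\le C\varepsilon$. Let $v^*$ be its projection on the resonant pairs. Then $\|(1+|E|)(v-v^*)\|\le CN\sqrt\varepsilon\le N_0^{-1}$. By (4.4), $v^*$ satisfies (a) or (b).

On the other scales, let $v$ be an $N$-mode at $n$. If $|E_n|>N^{1-2c/3}$, then (a) holds with $v^*=v$. Otherwise, let $N'$ and $N''$ be the largest dyadic numbers not exceeding $N^{1-c/2}$ and $N^{1-c/4}$.

By (4.2), each piece $\mathbf 1_{\mathcal C}v$ satisfies $\|L\mathbf 1_{\mathcal C}v\|\le2N^{-(1-\kappa)\tau}$. Retain the pieces of norm at least $N^{-\kappa\tau}$. After normalisation each of them is an $N'$-mode, because $2\kappa<c/2$. By (4.3) on scale $N'$, they all lie in one ball of radius $CN'^{\,1-c}$.

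Their normalised sum $\tilde v$ is therefore an $N''$-mode, because $\kappa<c/4$. For $\tau$ large, it satisfies $\|(1+|E|)(v-\tilde v)\|\le N^{-2}$. Now apply (B$_{N''}$) to $\tilde v$. ∎

### 4.5. Proof of (C$_N$)

In case (a) of (B$_N$), the mode is definite, since $|\langle v^*,Ev^*\rangle|\ge\frac12\|Ev^*\|\,\|v^*\|$ and $\|Ev\|\ge C^{-1}$.

In case (b) we have $|y-n|\le2N^{1-c}$, and it suffices to show that $|E_y|\le N^{-\tau/4}$. Translate so that $y=0$. Then $\theta=E_y$, and $v$ is within $o(1)$ of $Z_0$.

By (D$_{N/2}$) and Proposition 1 (i), $F(u)$ and its first $\xi$-derivatives are $O(N^{-\tau})$. For $N=N_0$ we use Proposition 1 (i) with $R=N_0$. Let $X$ be multiplication by $\omega\cdot n$, and put
$$P_i=(n_iu_n)_n,\qquad Q_i=\partial_{\xi_i}u.$$
Differentiating (2.4) with respect to the angles and to $\xi$, we get
$$L(0)P_i=(n_iF(u)_n)_n,\qquad L(0)Q_i=\partial_{\xi_i}[F(u)]+2\varepsilon\sum_k\mathcal A_{ki}XP_k.$$
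Pair these identities with $v$, and use $L(\theta)=L(0)-\theta(2X+\theta)$. The result is
$$\theta\langle(2X+\theta)P_i,v\rangle=O(N^{1-\tau}),\tag{4.5}$$
$$\theta\langle(2X+\theta)Q_i,v\rangle=2\varepsilon\sum_k\mathcal A_{ki}\langle XP_k,v\rangle+O(N^{-\tau}).\tag{4.6}$$

Suppose that $|\theta|>N^{-\tau/4}$. Then (4.5) gives $\langle XP_i,v\rangle=O(|\theta|)$. Inserting this in (4.6) gives $\langle XQ_i,v\rangle=o(1)$.

By (2.7), up to $O(\sqrt\varepsilon)$ and to factors bounded away from $0$ and $\infty$, the vectors $XP_i$ and $XQ_i$ are the even and the odd combination of $\phi_{j_i}$ at the sites $\pm e_i$. These combinations form a basis of $Z_0$. So the projection of $v$ on $Z_0$ is $o(1)$, a contradiction.

Finally, let $\theta=0$ and let $v$ be an even $N$-mode at $0$. It is not definite, since $\langle v,Ev\rangle=0$. So (b) holds with $|\omega\cdot y|\le N^{-\tau/4}$, and $y=0$ by Lemma 4.2 (i). Since $\mathcal A$ is invertible, (4.6) gives $\langle XP_i,v\rangle=O(N^{-\tau}/\varepsilon)=o(1)$. Also $\langle XQ_i,v\rangle=0$ by parity. We reach the same contradiction. ∎

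### 4.6. Proof of (D$_N$)

Let $\theta=0$ and $N_0\le R\le\sqrt N$. Choose a dyadic $N'$, of order $R$, such that $N'\ge pR$ and $|E_n|\le N'$ on $B(0,2pR)$. Consider the clusters on scale $N'$ which meet $B(0,pR)$.

Let $\mathcal C_0$ be the union of those which meet $B(0,30N'^{\,1-c})$. This set is symmetric. It lies in $B(0,N''^{\,1-c})$ for a dyadic $N''\le N$ of order $R$. By (C$_{N''}$), every even $v$ satisfies
$$\|\mathbf 1_{\mathcal C_0}v\|\le N''^{\,\tau}\|L\mathbf 1_{\mathcal C_0}v\|.$$

There is a simple resonance at $0$, because $E_0=0$. By (C$_{N'}$) and Lemma 4.2 (ii), there is thus no $N'$-mode at any site with $30N'^{\,1-c}\le|n|\le pR$. So each of the other clusters satisfies $\|\mathbf 1_{\mathcal C}v\|\le N'^{\,\tau}\|L\mathbf 1_{\mathcal C}v\|$.

Apply (4.2) and sum over the clusters. For even $v$ and large $\tau$ we obtain
$$\|v\|_{B(0,pR)}\le R^{2\tau}\|Lv\|_{B(0,2pR)}+R^{-\tau}\|v\|.$$

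Let $\psi$ be even and supported in $B(0,pR)$. By this inequality, $\langle\psi,v\rangle$ is a bounded linear functional of the pair $(R^{2\tau}\mathbf 1_{B(0,2pR)}Lv,\,R^{-\tau}v)$. The Riesz theorem gives an even $z$ supported in $B(0,2pR)$, depending linearly on $\psi$, with
$$\|z\|\le2R^{2\tau}\|\psi\|,\qquad\|Lz-\psi\|\le2R^{-\tau}\|\psi\|.$$
The equation itself then yields $\|z\|_{\ell^2(\mathcal X)}\le CR^{2\tau+2}\|\psi\|$. So $G\psi=z$ satisfies Definition 2.3. This closes the induction and proves Proposition 3. ∎

## 5. Proof of Proposition 1

Let $S_1$ be large in terms of $S,\tau,\nu,\delta_0$. Set
$$R_k=(2p)^kN_0,\qquad\rho_k=R_k^{-3\tau-5},\qquad e_0=N_0^{-S_1},\qquad e_{k+1}=e_k/R_k.$$
For small $\varepsilon$ we have $e_k\le R_k^{-S_1}$, and $e_k$ decays faster than any power of $R_k$.

We construct even sequences $u^k(\xi)$, defined on all of $\Xi'$ and supported in $B(0,R_k)$, together with nested sets $\mathcal G_k\subset\mathcal G_{-1}=\Xi$. Let $\mathcal U_k$ be the $\rho_k$-neighbourhood of $\mathcal G_k$, with $\mathcal U_{-1}=\Xi'$ and $\rho_{-1}=1$. We use the norms
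$$|z|_k=\sum_{|\mathbf a|\le\nu+2}\rho_k^{|\mathbf a|}\sup_{\mathcal U_k}\|\partial_\xi^{\mathbf a}z\|.$$
The inductive hypothesis is that $u^k$ satisfies (2.7) and $|F(u^k)|_{k-1}\le e_k$. For $k=0$ it follows from Lemma 2.2 with $K$ large.

Let $L^k$ be the differential of $F$ at $u^k$. Let $\mathcal G_k$ be the set of $\xi\in\mathcal G_{k-1}$ at which $L^k$ is solvable at scale $R_k$, with $2R_k^{-3}$ in place of $R_k^{-3}$. Take a maximal $\rho_k$-separated set $\{\xi^{(i)}\}$ in $\mathcal G_k$, and let $G^{(i)}$ be the corresponding approximate inverses.

Choose smooth functions $\zeta_i\ge0$, supported within $3\rho_k$ of $\xi^{(i)}$, such that $\sum\zeta_i=1$ on $\mathcal U_k$ and $|\partial^{\mathbf a}\zeta_i|\le C\rho_k^{-|\mathbf a|}$. Their supports have bounded overlap and lie in $\mathcal U_{k-1}$. Since $F(u^k)$ is supported in $B(0,pR_k)$, we may define
$$u^{k+1}=u^k-\sum_i\zeta_i\,G^{(i)}F(u^k).$$
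On all of $\Xi'$,
$$\|\partial_\xi^{\mathbf a}(u^{k+1}-u^k)\|_{\ell^2(\mathcal X)}\le C\rho_k^{-\nu-2}R_k^{3\tau}e_k.\tag{5.1}$$
For $S_1$ large this preserves (2.7), and the sequence converges to a limit $u$ which satisfies it.

On vectors supported in $B(0,2pR_k)$, the $\xi$-derivatives of $L^k$ are $O(R_k^2)$. Hence, on the support of $\zeta_i$, the operator $1-L^kG^{(i)}$ and its scaled derivatives have norm $O(R_k^{-3})$. Since $f$ is a polynomial and $\Phi\mathcal X\subset L^\infty$, Taylor's formula gives
$$|F(u^{k+1})|_k\le CR_k^{-3}e_k+CR_k^{6\tau+\nu}e_k^2\le e_{k+1}.$$
This completes the construction.

Suppose now that, at some $\xi\in\Xi$, the operator $L(0)$ computed at the limit $u$ is solvable at all scales in $[N_0,R)$. Let $k$ be the first index with $R_k\ge R$. By (5.1), $\|L(0)-L^i\|\le R_i^{-3\tau-3}$ for all $i$. It follows that $\xi\in\mathcal G_{k-1}$.

Therefore $F(u^k)$ and its first derivatives at $\xi$ are bounded by $e_k/\rho_{k-1}$. By (5.1), the difference $F(u)-F(u^k)$ and its first derivatives are at most $\frac12R_k^{-S}$. This proves (i).

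If solvability holds at all scales, then (i) gives $F(u)=0$. The rapid decay of $u_n$ follows from (5.1) and from the decay of $e_k$. ∎

## Appendix A1. Preliminary measure estimate

We prove Lemma 2.1. It is enough to consider $\mu$ in a compact interval of $(0,\infty)$. In both equations $\Omega_l=c_l\sqrt{p_l+\mu}$, where $0<c_l\le1$ is independent of $\mu$, and $p_l$ equals $\lambda_l$ or $\lambda_l^2$. Put $x_l=(p_l+\mu)^{-1}$.

The function $G(\mu)=\omega^0\cdot k+\sigma\Omega_j+\sigma'\Omega_{j'}$ is a sum of $\nu+2$ terms $z_l$, each a multiple of one frequency $\Omega_l$. For $r\ge1$,
$$G^{(r)}(\mu)=\tfrac12\big(\tfrac12-1\big)\cdots\big(\tfrac12-r+1\big)\sum_lz_lx_l^r,$$
so that $|G^{(r)}|\le C_r|k|$.

Choose $i$ with $|k_i|$ maximal. Since $\lambda_{j_i}$ is simple, $x_{j_i}$ is uniformly separated from $0$ and from all the other $x_l$. Combine the derivatives of orders $1,\dots,\nu+2$ using the coefficients of the polynomial $x\prod_{l\ne j_i}(x-x_l)$, where the product runs over the other $\nu+1$ terms. This isolates the term $z_{j_i}$, and gives
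$$\max_{1\le r\le\nu+2}|G^{(r)}(\mu)|\ge C^{-1}|k|,$$
uniformly in $k,j,j'$.

We can thus cut the interval into a bounded number of pieces, on each of which one derivative of order at most $\nu+2$ is bounded away from zero. The elementary sublevel set estimate then gives
$$\operatorname{meas}\{\mu:|G(\mu)|\le t\}\le Ct^{1/(\nu+2)},\qquad0<t<1.$$
Take $t=\gamma_*(|k|+\Omega_j+\Omega_{j'})^{-\tau_0}$. By (2.2), for $\tau_0$ large the sum of these measures over $k,j,j',\sigma,\sigma'$ is $O(\gamma_*^{1/(\nu+2)})$. Letting $\gamma_*\to0$ proves the lemma. ∎
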